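\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,centering,left=3.0cm,right=3.0cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rQ}{\mathrm{Q}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\rX}{\mathrm{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fx}{\mathfrak{x}}
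\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\m}{\mathcal{M}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}

\title[Completed cohomology of $G_2(\Z)$]{Completed Cohomology of $G_2(\Z)$ and the Calegari--Emerton Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Calegari--Emerton conjecture, with $p$ inverted, for the split group $G_2$ over $\Q$, for every prime $p$ and every tame level. In particular, its rational completed cohomology vanishes above the middle degree $4$, although $G_2(\Z)$ has Eisenstein cohomology in degrees $5$ and $6$. This group has no Shimura variety. We use instead modular symbols that are $p$-adically close to a fixed apartment, and characteristic varieties of Iwasawa modules.
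\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Consider a simply connected, almost simple $\Q$-group $\rG$ with $\rG(\R)$ noncompact, and its symmetric space $\rS=\rG(\R)/K_\infty$. Fix a prime $p$ and a tame level, that is, a compact open subgroup $K^p\subset \rG(\A_f^p)$. As $K_p$ runs through the compact open subgroups of $\rG(\Q_p)$, the groups $\Gamma=\rG(\Q)\cap K^pK_p$ give a tower of locally symmetric spaces $\rS_\Gamma=\Gamma\backslash\rS$. The \emph{completed cohomology} and \emph{completed homology} of this tower \cite{Em06,CE12} are
\[
\tH^q=\varprojlim_s\varinjlim_{K_p}H^q(\rS_\Gamma,\Z/p^s),\qquad
\tH_q=\varprojlim_{K_p}H_q(\rS_\Gamma,\Z_p).
\]
The compactly supported and Borel--Moore versions $\tH^q_c$ and $\tH_q^{BM}$ are defined likewise. The completed homology groups are finitely generated over the Iwasawa algebra $\Z_p[[K_p]]$. The \emph{codimension} of such a module $M$ is the least $i$ with $\Ext^i(M,\Z_p[[K_p]])\neq0$, and it does not depend on $K_p$. Put
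\[
l_0=\rank \rG(\R)-\rank K_\infty,\qquad q_0=\tfrac12(\dim\rS-l_0).
\]
The conjecture of Calegari and Emerton \cite{CE12}, as stated in \cite[Conjecture 1.3]{HJ23}, has four parts.
\begin{enumerate}
\item[(CE1)] $\tH^q=\tH^q_c=0$ for $q>q_0$.
\item[(CE2)] $\tH_q=\tH_q^{BM}=0$ for $q>q_0$, and both modules are $p$-torsion free for $q=q_0$.
\item[(CE3)] $\tH_q$ and $\tH_q^{BM}$ have codimension at least $q_0+l_0-q$ for $q<q_0$.
\item[(CE4)] $\tH_{q_0}$ and $\tH_{q_0}^{BM}$ have codimension $l_0$.
\end{enumerate}
Its \emph{rational form} is obtained by inverting $p$ throughout.

The general results on this conjecture come from the $p$-adic geometry of Shimura varieties. Scholze \cite{Sch15} proved (CE1) for $\tH_c^q$ in the case of Hodge type. Hansen and Johansson \cite{HJ23} proved the conjecture for semisimple groups of pre-abelian type, and Rodr\'iguez Camargo \cite{RC} proved the rational form of (CE1) for all Shimura varieties. For recent work below the middle degree, see \cite{LP26,Pan26}. Apart from these cases, a few groups of small rank can be handled by the congruence subgroup property, bounds on the cohomological dimension and Poincar\'e duality \cite[\S1.2]{HJ23}. Part (CE4) is known whenever $l_0=0$ \cite{CE09}.

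We prove the rational form of the conjecture for the Chevalley group $G_2$. Here $\dim\rS=8$, $l_0=0$ and $q_0=4$. To our knowledge it was not known for any noncompact group of type $G_2$, $F_4$ or $E_8$, the types which have no Hermitian real form.

The vanishing is not visible at finite level. The virtual cohomological dimension of $G_2(\Z)$ is $6$, and Bajpai and Guan \cite{BG20}, who computed its boundary and Eisenstein cohomology for all highest weights, found Eisenstein classes in degrees $5$ and $6$. The elementary tools just mentioned show that degree $6$ disappears rationally in the tower. In degree $5$ they leave an obstruction, namely the codimension one part of $\tH_2$. The theory of $L^2$-Betti numbers shows only that $\tH_2$ has positive codimension. Our main task is to improve this bound.

The method is as follows. Up to contributions of parabolic subgroups, $\tH_2$ is generated by modular symbols attached to apartments of the Tits building. Each apartment belongs to a subgroup $\SL_3\subset G_2$, and arithmetic subgroups of $\SL_3$ have no $L^2$-homology. Hence each symbol is torsion over the Iwasawa algebra of its own $\SL_3$. We show that the apartments in an arbitrarily small $p$-adic neighbourhood of a single one already suffice. Their subgroups $\SL_3$ all have the same Lie algebra $\bar\fh$ modulo $p$. It follows that a component of small codimension of the characteristic variety of $\tH_2[1/p]$ cannot dominate $\bar\fh^*$. Varying the apartment then excludes components of codimension at most $2$.

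Several ingredients have antecedents. The ranks of completed homology were related to $L^2$-Betti numbers in \cite{CE09,BLLS14}. Characteristic varieties are a standard tool for Iwasawa modules \cite{CSS03,AW13}. The action on the Tits building was used in \cite{ABFG} to control homology in degrees below the $\Q$-rank, whereas we work in the degree equal to the rank. Generation of the Steinberg module by integral apartments goes back to Ash and Rudolph \cite{AR79}, and was proved for $G_2$ by Gentili \cite{Ge26}. We need a different generation statement, Proposition~\ref{prop-apartments}, and we prove it directly.

\subsection{Main results} The following hold for every prime $p$ and every tame level.
\begin{itemize}
\item Theorem~\ref{thm-main} establishes the rational form of (CE1)--(CE4) for $G_2$. It also shows that $\tH_2[1/p]$ has codimension at least $3$.
\item Corollary~\ref{cor-finite} gives a constant $c$, independent of $s$, such that $p^c$ times any class of degree at least $5$ with coefficients in $\Z/p^s$ dies in the tower.
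\end{itemize}
Two stronger statements are not proved here. The first is the integral conjecture: our analytic input is in characteristic zero, and it leaves open the existence of torsion of bounded exponent. The second concerns the original formulation in \cite{CE12}, which asks for strict inequalities in (CE3). We obtain these for $q\le2$, but not for $q=3$.

\subsection{Overview of the article} Section~\ref{preli} collects facts on $G_2$, Iwasawa algebras and characteristic varieties. Section~\ref{boundary} treats the parabolic subgroups and the Borel--Serre boundary. Section~\ref{symbols} constructs the generators of the second homology. Section~\ref{completed} states and proves the main theorem.

\section{Preliminaries}\label{preli}

We fix notation and recall the known results that enter the proof. From now on $\rG=G_2$, and $k$ is an algebraic closure of $\F_p$.

\subsection{Structure theory}\label{structure}
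Let $\bO$ be the split octonion algebra over $\Z$. Its elements are the Zorn matrices
\[
x=\begin{pmatrix}a&u\\ v&b\end{pmatrix},\qquad a,b\in\Z,\quad u,v\in\Z^3.
\]
The trace and norm are $t(x)=a+b$ and $\nu(x)=ab-u\cdot v$, and $x^2-t(x)x+\nu(x)=0$. The form $\nu$ is a sum of four hyperbolic planes. Its polar form $\langle\ ,\ \rangle$ is therefore nondegenerate in every characteristic.

We use the following standard facts; see \cite[Chapters 1 and 2]{SV00} and \cite[Appendix B]{Co15}.
\begin{itemize}
\item The automorphism scheme of $\bO$ is the Chevalley group $\rG$. It fixes $1$ and preserves $\nu$.
\item The stabilizer of the idempotent $\mathrm{diag}(1,0)$ is $\rH=\SL_3$, which acts by $(u,v)\mapsto(hu,{}^th^{-1}v)$. The diagonal torus $\rT$ of $\rH$ is a split maximal torus of $\rG$, and the roots of $\rH$ are the six long roots of $\rG$.
\item The group $\rG(\Q)$ is transitive on the idempotents of $\bO\otimes\Q$ other than $0$ and $1$.
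\end{itemize}
A proper parabolic $\Q$-subgroup of $\rG$ has Levi quotient $\mathrm{GL}_2$ or $\mathbb{G}_m^2$. Its unipotent radical has dimension $5$ or $6$ respectively.

\subsection{Congruence subgroups and Iwasawa algebras}\label{iwasawa}
Let $K(n)$ be the kernel of $\rG(\Z_p)\to\rG(\Z/p^n)$. Fix a tame level $K^p$ and put
\[
K=K(2),\qquad \Gamma_n=\rG(\Q)\cap K^pK(n),\qquad \Gamma=\Gamma_2.
\]
The group $\Gamma$ is torsion free, and it is dense in $K$ by strong approximation.

For a connected algebraic $\Q$-subgroup $\rX\subset\rG$ we write
\[
K_\rX=K\cap\rX(\Q_p),\qquad \fx=\mathrm{Lie}(\rX)(\Q_p)\cap\End(\bO\otimes\Z_p),\qquad \bar\fx=\fx\otimes_{\Z_p}k.
\]
These lattices are saturated, so $\bar\fx\subset\bar\fg\subset\End(\bO\otimes k)$. Conjugation by $K$ is trivial on $\End(\bO\otimes k)$. Hence
\begin{equation}\label{eq:same}
\text{$\rX$ and $\gamma\rX\gamma^{-1}$ give the same subspace of $\bar\fg$ for all $\gamma\in\rG(\Q)\cap K$.}
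\end{equation}
The group $K_\rX=\exp(p^2\fx)$ is a uniform pro-$p$ group. Filter $\F_p[[K_\rX]]$ by the powers of its augmentation ideal. Lazard's theorem \cite[Theorem 7.24]{DDMS} gives
\begin{equation}\label{eq:lazard}
\gr\F_p[[K_\rX]]\otimes k=\Sym(\bar\fx),
\end{equation}
where the symbol of $\exp(p^2X)-1$ corresponds to the reduction of $X\in\fx\setminus p\fx$. This identification is compatible with the inclusion $K_\rX\subset K$.

For a closed subgroup $K'\subset K$ put $\Lambda(K')=\Z_p[[K']][1/p]$, and put $\Lambda=\Lambda(K)$. These rings are noetherian domains, so the torsion elements of a module form a submodule. If $K'\subset K''$, then $\Lambda(K'')$ is flat over $\Lambda(K')$, because $\Z_p[[K'']]$ is a product of copies of the noetherian ring $\Z_p[[K']]$.

For an abstract subgroup $\Delta\subset K'$ and a left $\Delta$-module $A$, define the left $\Lambda(K')$-module
\[
\cH^{K'}_q(\Delta,A)=\Tor_q^{\Z[\Delta]}(\Lambda(K'),A).
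\]
We omit $A$ when $A=\Z$, and we omit $K'$ when $K'=K$. If $\overline\Delta$ is the closure of $\Delta$, flatness gives
\begin{equation}\label{eq:basechange}
\cH^{K'}_q(\Delta,A)=\Lambda(K')\otimes_{\Lambda(\overline\Delta)}\cH^{\overline\Delta}_q(\Delta,A).
\end{equation}

\subsection{Poincar\'e duality and ranks}\label{duality}
The Borel--Serre compactification $\overline\rS_\Gamma$ is a compact oriented $8$-manifold with boundary $\partial\rS_\Gamma$, and it is a classifying space for $\Gamma$ \cite{BS73}. A triangulation gives a finite complex $\widetilde C_\bullet$ of finite free $\Z_p[[K]]$-modules with homology $\tH_\bullet$. In particular $\tH_q[1/p]=\cH_q(\Gamma)$. By \cite[\S1]{CE12} we have
\begin{equation}\label{eq:dual}
\tH^q[1/p]=\Hom_{\mathrm{cts}}(\tH_q,\Q_p),\qquad \tH^q_c[1/p]=\Hom_{\mathrm{cts}}(\tH^{BM}_q,\Q_p),
\end{equation}
and there is a Poincar\'e duality spectral sequence
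\begin{equation}\label{eq:ss}
E_2^{i,j}=\Ext^i_\Lambda(\tH_j[1/p],\Lambda)\Longrightarrow\tH^{BM}_{8-i-j}[1/p].
\end{equation}

The following known result is our only analytic input.

\begin{lema}\label{lem-rank}
\begin{enumerate}
\item[(a)] The $\Lambda$-module $\cH_q(\Gamma)$ is torsion for $q\neq4$, and it has positive rank for $q=4$.
\item[(b)] Let $\rX$ be a $\rG(\Q)$-conjugate of $\rH$, and let $\Delta\subset\rX(\Q)\cap K$ be an arithmetic subgroup of $\rX$. Then $\cH_q^{K_\rX}(\Delta)$ is a torsion $\Lambda(K_\rX)$-module for every $q$.
\end{enumerate}
\end{lema}

\begin{proof}
For a subgroup $\Delta\subset K$ with a finite classifying space, the rank of $\cH_q^{\overline\Delta}(\Delta)$ is the $q$-th $L^2$-Betti number of $\Delta$ \cite[\S2, proof of Theorem 1.1]{BLLS14}. For a lattice in a semisimple Lie group, this number is nonzero exactly when $l_0=0$ and $q$ is half the dimension of the symmetric space \cite{Bo85,CG85}. We have $l_0=0$ for $G_2(\R)$ and $l_0=1$ for $\SL_3(\R)$. This gives (a), and together with \eqref{eq:basechange} it gives (b).
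\end{proof}

\subsection{Characteristic varieties}\label{charvar}
Put $\Omega=\F_p[[K]]$. A finitely generated $\Omega$-module $N$ has a good filtration. By \eqref{eq:lazard}, the support of $\gr N$ is a closed subset of the $14$-dimensional space $\bar\fg^*$. We use three standard facts on filtered rings \cite{LvO96}. The support is independent of the good filtration. The support of an extension is the union of the supports of its two ends. The group $\Ext^i_\Omega(N,\Omega)$ vanishes whenever $\Ext^i_{\gr\Omega}(\gr N,\gr\Omega)$ does.

Let $M$ be a finitely generated $\Lambda$-module. Choose a lattice in $M$, that is, a finitely generated $\Z_p[[K]]$-submodule $M_0$ with $M_0[1/p]=M$. The \emph{characteristic variety} $\Ch(M)\subset\bar\fg^*$ is the support of $\gr(M_0/pM_0)$.

\begin{lema}\label{lem-ch}
The set $\Ch(M)$ is independent of $M_0$, and it has the following properties.
\begin{enumerate}
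\item[(a)] For a submodule $M'\subset M$ we have $\Ch(M)=\Ch(M')\cup\Ch(M/M')$.
\item[(b)] We have $\Ext^i_\Lambda(M,\Lambda)=0$ for $i<\codim\Ch(M)$.
\item[(c)] If $y\in M$ is killed by a nonzero element of $\Lambda(K_\rX)$, then the image of $\Ch(\Lambda y)$ under the restriction map $\bar\fg^*\to\bar\fx^*$ is not Zariski dense.
\item[(d)] If $y\in M$ is fixed by an open subgroup of $K_\rX$, then $\Ch(\Lambda y)\subset\bar\fx^\perp$.
\end{enumerate}
\end{lema}

\begin{proof}
Any two lattices are joined by a finite chain of steps of the form $pM_0\subset M_1\subset M_0$. For such a step, both $M_0/pM_0$ and $M_1/pM_1$ are extensions whose ends are $M_0/M_1$ and $M_1/pM_0$. This proves independence.

For (a), take the lattice $M_0\cap M'$ in $M'$ and the image of $M_0$ in $M/M'$. The latter has no $p$-torsion, so the sequence of lattices remains exact modulo $p$.

For (b), put $N=M_0/pM_0$ and let $i<\codim\Ch(M)$. Since $\gr\Omega$ is a polynomial ring, $\Ext^i_{\gr\Omega}(\gr N,\gr\Omega)=0$. Since $M_0$ has no $p$-torsion, it follows that
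\[
\Ext^i_{\Z_p[[K]]}(M_0,\Omega)=\Ext^i_\Omega(N,\Omega)=0.
\]
Thus multiplication by $p$ is surjective on the finitely generated module $\Ext^i_{\Z_p[[K]]}(M_0,\Z_p[[K]])$. This module vanishes by Nakayama's lemma.

For (c), scale the annihilating element $f$ so that it lies in $\Z_p[[K_\rX]]$ and has nonzero reduction $\bar f$. The reduction of the lattice $\Z_p[[K]]y$ is a quotient of $\Omega/\Omega\bar f$. Hence the symbol of $\bar f$ vanishes on $\Ch(\Lambda y)$. By \eqref{eq:lazard} this symbol is a nonzero element of $\Sym(\bar\fx)\subset\Sym(\bar\fg)$.

For (d), apply the same argument to $f=\exp(p^2X)^{p^r}-1$, with $X\in\fx\setminus p\fx$ and $r$ large. The symbol of $\bar f$ is the $p^r$-th power of the reduction of $X$.
\end{proof}

We shall meet modules that are not finitely generated. Call a class of modules \emph{localizing} if it is closed under submodules, quotients, extensions and direct sums. The torsion $\Lambda(K')$-modules form such a class.

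For an irreducible closed set $Z\subset\bar\fg^*$, call a $\Lambda$-module \emph{$Z$-negligible} if $Z\not\subset\Ch(\Lambda y)$ for each of its elements $y$. Call it \emph{small} if $\codim\Ch(\Lambda y)\ge5$ for each $y$. Since $\Lambda$ is noetherian, Lemma~\ref{lem-ch}(a) shows that both classes are localizing and that both conditions can be tested on generators. A small module is $Z$-negligible whenever $\codim Z\le4$.

\section{Homology of the boundary components}\label{boundary}

At finite level, the cohomology of the unipotent radicals produces boundary classes in all degrees up to $7$, as computed in \cite{BG20}. In the tower it disappears. This principle is well known \cite{CE12,HJ23}, and we record the form that we need.

\subsection{Parabolic subgroups}

\begin{lema}\label{lem-parabolic}
Let $\rP\subset\rG$ be a connected $\Q$-subgroup with unipotent radical $\rN$. Let $\Delta\subset\rP(\Q)\cap K$ be an arithmetic subgroup of $\rP$, and put $\Delta_\rN=\Delta\cap\rN(\Q)$. Then
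\begin{equation}\label{eq:levi}
\cH_q^{\overline\Delta}(\Delta)=\Tor_q^{\Z[\Delta/\Delta_\rN]}\big(\Z_p[[\overline\Delta/\overline{\Delta_\rN}]][1/p],\Z\big).
\end{equation}
For every closed subgroup $K'\subset K$ containing $\Delta$, the module $\cH_q^{K'}(\Delta)$ is generated by vectors fixed by an open subgroup of $K_\rN$. In particular it is torsion if $\rN\neq1$, and $\cH_q(\Delta)$ is small if $\dim\rN\ge5$.
\end{lema}

\begin{proof}
The group $\Delta_\rN$ is an arithmetic subgroup of $\rN$. Its closure is open in $K_\rN$ and is its pro-$p$ completion. Choose a central series of $\Delta_\rN$ with quotients $\Z$. The closures form a central series with quotients $\Z_p$. The homology of $\Z$ with coefficients in $\Z_p[[\Z_p]]=\Z_p[[T]]$ is computed by multiplication by $T$, so it is $\Z_p$ in degree $0$ and vanishes otherwise. Induction along the series, using flatness and the Hochschild--Serre spectral sequence, shows that $\cH_q^{\overline{\Delta_\rN}}(\Delta_\rN)$ is $\Q_p$ for $q=0$ and is zero for $q>0$.

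By \eqref{eq:basechange}, the homology $\cH_\bullet^{\overline\Delta}(\Delta_\rN)$ is therefore $\Z_p[[\overline\Delta/\overline{\Delta_\rN}]][1/p]$, placed in degree $0$. The Hochschild--Serre spectral sequence for $\Delta_\rN\subset\Delta$ now gives \eqref{eq:levi}. The normal subgroup $\overline{\Delta_\rN}$ of $\overline\Delta$ acts trivially on the right hand side. The remaining assertions follow from \eqref{eq:basechange} and Lemma~\ref{lem-ch}(d).
\end{proof}

\subsection{The Borel--Serre boundary}
Put $\tH_q(\partial)=\varprojlim_nH_q(\partial\rS_{\Gamma_n},\Z_p)$. There is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to\tH_q(\partial)\to\tH_q\to\tH_q^{BM}\to\tH_{q-1}(\partial)\to\cdots.
\end{equation}

\begin{prop}\label{prop-boundary}
The module $\tH_q(\partial)[1/p]$ is small for every $q$, and it vanishes for $q\ge2$.
\end{prop}

\begin{proof}
The closed face of $\partial\rS_\Gamma$ attached to a parabolic $\Q$-subgroup $\rP$ is a classifying space for $\Gamma_\rP=\Gamma\cap\rP(\Q)$. Since the rank is two, the faces give a Mayer--Vietoris sequence
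\[
\bigoplus_{\rP\text{ maximal}}\cH_q(\Gamma_\rP)\longrightarrow\tH_q(\partial)[1/p]\longrightarrow\bigoplus_{\rP\text{ minimal}}\cH_{q-1}(\Gamma_\rP),
\]
where the sums run over $\Gamma$-conjugacy classes. The outer terms are small by Lemma~\ref{lem-parabolic}. The image of $\Gamma_\rP$ in the Levi quotient is virtually free for maximal $\rP$ and finite for minimal $\rP$. The coefficients in \eqref{eq:levi} are $\Q$-vector spaces, so both outer terms vanish for $q\ge2$.
\end{proof}

\section{Modular symbols near an apartment}\label{symbols}

We replace the Tits building by a $p$-adic neighbourhood of one apartment. The result of this section is Theorem~\ref{thm-symbols}.

\subsection{The graph}\label{graph}
Number the twelve Borel subgroups containing $\rT$ cyclically as $\rB_i=\rT\rU_i$, with $i\in\Z/12$. Let $\rQ_i=\rM_i\rN_i$ be the maximal parabolic subgroup containing $\rB_i$ and $\rB_{i+1}$, with Levi factor $\rM_i\supset\rT$. Then $\rB_{i+6}$ is opposite to $\rB_i$, and $\rQ_{i+6}$ is opposite to $\rQ_i$. Write $\rU_\alpha$ for the root subgroup of a root $\alpha$. All these groups are defined over $\Z$.

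Fix $n\ge2$. For any one of these groups $\rX$, and also for $\rX=\rG$ and $\rX=\rH$, put
\[
\rX^\flat=\rX(\Q)\cap K(n)=\ker\big(\rX(\Z_{(p)})\to\rX(\Z/p^n)\big).
\]
The big cell is an open subscheme containing the identity, and $\Z_{(p)}$ is a local ring. Hence multiplication gives a bijection
\begin{equation}\label{eq:gauss}
\rU_{i+6}^\flat\times\rT^\flat\times\rU_i^\flat\longrightarrow\rG^\flat.
\end{equation}
For the same reason, if $\pm\alpha$ are the roots of $\rM_i$, then
\begin{equation}\label{eq:gausslevi}
\rM_i^\flat=\rU_{-\alpha}^\flat\rT^\flat\rU_\alpha^\flat=\rU_\alpha^\flat\rT^\flat\rU_{-\alpha}^\flat.
\end{equation}
We also have $\rQ_i^\flat=\rM_i^\flat\rN_i^\flat$, and the groups $\rU_i^\flat$ and $\rN_i^\flat$ are the products of the $\rU_\alpha^\flat$ that they contain. Thus each of $\rG^\flat$, $\rQ_i^\flat$ and $\rH^\flat$ is generated by $\rT^\flat$ and the $\rU_\alpha^\flat$ that it contains. For $\rH^\flat$ this uses the big cell of $\SL_3$.

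Let $\cB$ be the oriented graph with vertex set $\coprod_i\rG^\flat/\rQ_i^\flat$ and edge set $\coprod_i\rG^\flat/\rB_i^\flat$, in which $\gamma\rB_i^\flat$ goes from $\gamma\rQ_{i-1}^\flat$ to $\gamma\rQ_i^\flat$. The trivial cosets form a circuit $\Sigma$ of length $12$. Let $\cB_\rH\subset\cB$ be the union of the translates of $\Sigma$ under $\rH^\flat$.

\begin{prop}\label{prop-apartments}
The graphs $\cB$ and $\cB_\rH$ are connected, and $H_1(\cB,\Z)$ is generated by the classes $\gamma[\Sigma]$ with $\gamma\in\rG^\flat$.
\end{prop}

The proof uses the Gauss decomposition in a way familiar from the study of Steinberg groups over local rings; compare \cite{St73}.

\begin{proof}
Both $\rG^\flat$ and $\rH^\flat$ are generated by subgroups that fix a vertex of $\Sigma$. This proves connectedness.

Attach a $2$-cell to $\cB$ along $\gamma\Sigma$ for each $\gamma\in\rG^\flat/\rT^\flat$. It suffices to show that the resulting complex is simply connected. The group $\rG^\flat$ acts on it with a closed $12$-gon as strict fundamental domain. The stabilizers of the face, edges and vertices of this polygon are $\rT^\flat$, the $\rB_i^\flat$ and the $\rQ_i^\flat$. Let $\widehat G$ be the colimit of these groups along their inclusions. The fundamental group of the complex is the kernel of $\widehat G\to\rG^\flat$ \cite[Chapter II.12]{BH99}. We show that this map is injective.

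Each $\rQ_i^\flat$ embeds in $\widehat G$, since it embeds in $\rG^\flat$. All copies of $\rT^\flat$ are identified in $\widehat G$. For a root $\alpha$, the parabolic subgroups $\rQ_i$ containing $\rU_\alpha$ are seven consecutive vertices of $\Sigma$, and the six Borel subgroups between them also contain $\rU_\alpha$. So all copies of $\rU_\alpha^\flat$ are identified as well. The subgroups $\rT^\flat$ and $\rU_\alpha^\flat$ generate $\widehat G$.

Consider the product sets
\[
E_i=\rU_{i+6}^\flat\,\rT^\flat\,\rU_i^\flat\subset\widehat G.
\]
If $\alpha$ is the root of $\rB_i$ which is not a root of $\rB_{i+1}$, then
\[
E_i=\rN_{i+6}^\flat\,\big(\rU_{-\alpha}^\flat\rT^\flat\rU_\alpha^\flat\big)\,\rN_i^\flat,\qquad
E_{i+1}=\rN_{i+6}^\flat\,\big(\rU_\alpha^\flat\rT^\flat\rU_{-\alpha}^\flat\big)\,\rN_i^\flat.
\]
The two middle factors can be computed inside $\rQ_i^\flat$, where they agree by \eqref{eq:gausslevi}. Hence $E=E_i$ is independent of $i$. It is therefore stable under left multiplication by every $\rU_j^\flat$, and also by $\rT^\flat$. Since it contains $1$, we get $E=\widehat G$. By \eqref{eq:gauss}, the set $E$ maps injectively to $\rG^\flat$.
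\end{proof}

\subsection{Homology of a group acting on a graph}

\begin{lema}\label{lem-graph}
Let $\Delta\subset K'$ act on a connected oriented graph $Y$, preserving the orientation. Let $\cC$ be a localizing class of $\Lambda(K')$-modules. Suppose that $\cH_q^{K'}(\Delta_\sigma)\in\cC$ for all $q$ and all vertex and edge stabilizers $\Delta_\sigma$. Then $\cH_1^{K'}(\Delta)\in\cC$, and there is a homomorphism
\[
\cH_2^{K'}(\Delta)\longrightarrow\Lambda(K')\otimes_{\Z[\Delta]}H_1(Y,\Z)
\]
whose kernel and cokernel lie in $\cC$.
\end{lema}

\begin{proof}
Write $F_q(A)=\cH_q^{K'}(\Delta,A)$, and let $C_1\to C_0$ be the chain complex of $Y$. By Shapiro's lemma, $F_q(C_0)$ and $F_q(C_1)$ are direct sums of modules $\cH_q^{K'}(\Delta_\sigma)$. So they lie in $\cC$. Since $Y$ is connected, the image $D$ of $C_1\to C_0$ fits into exact sequences
\[
0\to D\to C_0\to\Z\to0,\qquad 0\to H_1(Y,\Z)\to C_1\to D\to0.
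\]
The connecting maps $F_2(\Z)\to F_1(D)$ and $F_1(D)\to F_0(H_1(Y,\Z))$ have kernels and cokernels in $\cC$. Their composite is the required homomorphism. Finally, $F_1(C_0)\to F_1(\Z)\to F_0(D)$ is exact, and $F_0(D)$ is a quotient of $F_0(C_1)$.
\end{proof}

\subsection{Generators of the second homology}

\begin{thm}\label{thm-symbols}
Let $\rX$ be a $\rG(\Q)$-conjugate of $\rH$. There are a subgroup $\Delta\subset\Gamma$ of finite index and a $\Lambda$-module $M$ with the following properties.
\begin{enumerate}
\item The module $\cH_1(\Delta)$ is small, and there is a homomorphism $\cH_2(\Delta)\to M$ with small kernel and cokernel.
\item The module $M$ has a set of generators, each of which is killed by a nonzero element of $\Lambda(K_{\gamma\rX\gamma^{-1}})$ for some $\gamma\in\rG(\Q)\cap K$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\rX=g\rH g^{-1}$ with $g\in\rG(\Q)$. Choose the integer $n$ of Section~\ref{graph} so large that $gK(n)g^{-1}\subset K$. Put
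\[
\cG=g\rG^\flat g^{-1}=\rG(\Q)\cap gK(n)g^{-1},\qquad\Delta=\Gamma\cap\cG.
\]
Then $\cG\subset K$, and $\Delta$ has finite index in $\Gamma$. Let $\gamma\in\cG$ act on $\cB$ through $g^{-1}\gamma g$, and set
\[
M=\Lambda\otimes_{\Z[\Delta]}H_1(\cB,\Z).
\]

The stabilizer in $\Delta$ of a vertex or edge of $\cB$ is $\Delta\cap\rP(\Q)$ for a proper parabolic $\Q$-subgroup $\rP$ of $\rG$. Its homology is small by Lemma~\ref{lem-parabolic}. Since $\cB$ is connected, Lemma~\ref{lem-graph} gives (1).

By Proposition~\ref{prop-apartments}, the elements $1\otimes\gamma[\Sigma]$ with $\gamma\in\cG$ generate $M$. Fix such a $\gamma$, and put
\[
\rX'=\gamma\rX\gamma^{-1},\qquad\Delta'=\Delta\cap\rX'(\Q),\qquad Y=\gamma\cB_\rH.
\]
The group $\Delta'$ is an arithmetic subgroup of $\rX'$. It lies in $\cG\cap\rX'(\Q)=\gamma g\rH^\flat g^{-1}\gamma^{-1}$, so it acts on the connected graph $Y$.

Each $\rH\cap\rB_i$ is a Borel subgroup of $\rH$, and no $\rQ_i$ contains $\rH$. Hence the vertex and edge stabilizers of $\Delta'$ on $Y$ are arithmetic subgroups of proper parabolic subgroups of $\rX'$. By Lemma~\ref{lem-parabolic}, we can apply Lemma~\ref{lem-graph} to the class of torsion $\Lambda(K_{\rX'})$-modules. The module $\cH_2^{K_{\rX'}}(\Delta')$ is torsion by Lemma~\ref{lem-rank}(b). It follows that
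\[
\Lambda(K_{\rX'})\otimes_{\Z[\Delta']}H_1(Y,\Z)
\]
is torsion. This module maps $\Lambda(K_{\rX'})$-linearly to $M$, and its image contains $1\otimes\gamma[\Sigma]$ because $\gamma\Sigma\subset Y$. This proves (2).
\end{proof}

\section{Completed cohomology}\label{completed}

\subsection{Main result on the completed cohomology of $G_2$}

\begin{thm}\label{thm-main}
Let $\rG$ be the split group of type $G_2$ over $\Q$. The following hold for every prime $p$ and every tame level $K^p$.
\begin{enumerate}
\item For $q>4$,
\[
\tH^q[1/p]=\tH^q_c[1/p]=0\qquad\text{and}\qquad\tH_q[1/p]=\tH_q^{BM}[1/p]=0.
\]
\item The modules $\tH_4[1/p]$ and $\tH_4^{BM}[1/p]$ are isomorphic and have codimension $0$.
\item For $q=3,2,1,0$, the modules $\tH_q[1/p]$ and $\tH_q^{BM}[1/p]$ have codimension at least $1,3,5,14$ respectively.
\end{enumerate}
In particular, the rational form of the Calegari--Emerton conjecture holds for $\rG$.
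\end{thm}

\subsection{General strategy}
The essential point is the bound in degree $2$. We first deduce from Theorem~\ref{thm-symbols} that a large component of $\Ch(\cH_2(\Gamma))$ dominates none of the spaces $\bar\fx^*$, for $\rX$ conjugate to $\rH$. A general conormal space of this component then contains a nonzero derivation killing any given null octonion over $\F_p$. We show that a space of derivations with this property has dimension at least $3$. Poincar\'e duality converts the resulting bound into vanishing.

\subsection{Projections of the characteristic variety}

\begin{prop}\label{prop-projection}
The module $\cH_1(\Gamma)$ is small. Let $Z$ be an irreducible component of $\Ch(\cH_2(\Gamma))$ of codimension at most $4$, and let $\rX$ be any $\rG(\Q)$-conjugate of $\rH$. Then the image of $Z$ in $\bar\fx^*$ is not Zariski dense.
\end{prop}

\begin{proof}
Take $\Delta$ and $M$ as in Theorem~\ref{thm-symbols}. The index $[\Gamma:\Delta]$ is invertible in $\Lambda$, so by transfer the $\Lambda$-linear maps $\cH_q(\Delta)\to\cH_q(\Gamma)$ are surjective. The first assertion follows.

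Suppose that $Z$ has dense image in $\bar\fx^*$. By \eqref{eq:same}, all the groups $\gamma\rX\gamma^{-1}$ in Theorem~\ref{thm-symbols}(2) give the same subspace $\bar\fx$. For each of the generators $y$ provided there, Lemma~\ref{lem-ch}(c) therefore gives $Z\not\subset\Ch(\Lambda y)$. So $M$ is $Z$-negligible. Small modules are $Z$-negligible too, since $\codim Z\le4$. Hence $\cH_2(\Delta)$ is $Z$-negligible, and so is its finitely generated quotient $\cH_2(\Gamma)$. This contradicts $Z\subset\Ch(\cH_2(\Gamma))$.
\end{proof}

\subsection{Derivations of the octonions}
Call an octonion \emph{null} if it is nonzero and has norm zero. The next two lemmas hold for all $p$, including $2$ and $3$.

\begin{lema}\label{lem-lift}
For every null $\bar x\in\bO\otimes\F_p$ there is a $\rG(\Q)$-conjugate $\rX$ of $\rH$ such that $\bar\fx$ kills $\bar x$.
\end{lema}

\begin{proof}
One of the eight Zorn coordinates of $\bar x$ is nonzero. Where this coordinate is invertible, the equation $\nu=0$ expresses the coordinate paired with it in terms of the other seven. Arbitrary lifts of these seven coordinates thus give null lifts $x\in\bO\otimes\Z_{(p)}$ of $\bar x$. Such lifts are Zariski dense in the irreducible quadric $\nu=0$ over $\Q$. So we can choose one with $t(x)\neq0$ in $\Q$.

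Then $x/t(x)$ is an idempotent of $\bO\otimes\Q$ other than $0$ and $1$. Its stabilizer $\rX$ is conjugate to $\rH$ by Section~\ref{structure}. The lattice $\fx$ kills $x$, so $\bar\fx$ kills $\bar x$.
\end{proof}

\begin{lema}\label{lem-pencil}
Let $W\subset\bar\fg$ be a $k$-subspace. Suppose that every null element of $\bO\otimes\F_p$ is killed by some nonzero element of $W$. Then $\dim W\ge3$.
\end{lema}

\begin{proof}
Otherwise $W$ lies in the span of two linearly independent elements $X,Y\in\bar\fg$. Then $Xx\wedge Yx=0$ for every null $x\in\bO\otimes\F_p$.

Let $Q$ be a coordinate of $x\mapsto Xx\wedge Yx$. It is a quadratic form on $\bO\otimes k$. Choose a basis $e_1,f_1,\dots,e_4,f_4$ of $\bO\otimes\F_p$, with coordinates $a_i,b_i$, in which $\nu=\sum a_ib_i$. The form $Q$ vanishes on each basis vector, and on each sum of two distinct basis vectors other than the sums $e_i+f_i$. So $Q=\sum c_ia_ib_i$. Evaluation at the null vectors $e_i+f_i+e_j-f_j$ with $i\ne j$ shows that all the $c_i$ are equal. Thus $Q$ is a multiple of $\nu$. But $Q(1)=0$, because derivations kill $1$, while $\nu(1)=1$. Hence $Q=0$, and
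\begin{equation}\label{eq:wedge}
Xx\wedge Yx=0\qquad\text{for all }x\in\bO\otimes k.
\end{equation}

Since $\rG$ preserves $\nu$, the bilinear form $(x,x')\mapsto\langle Xx,x'\rangle$ is alternating. It is nonzero, so $X$ has rank at least $2$. Whenever $Xx\neq0$, equation \eqref{eq:wedge} gives $Yx=c(x)Xx$ for a scalar $c(x)$. If $Xx$ and $Xx'$ are independent, linearity gives $c(x)=c(x+x')=c(x')$. If they are nonzero and proportional, compare both with a third vector whose image is independent of them. Thus $c(x)$ is a constant $c$. The map $Y-cX$ vanishes outside the proper subspace $\ker X$, so it is zero. This contradicts the independence of $X$ and $Y$.
\end{proof}

\subsection{The second completed homology}

\begin{prop}\label{prop-h2}
The variety $\Ch(\cH_2(\Gamma))$ has codimension at least $3$ in $\bar\fg^*$.
\end{prop}

\begin{proof}
Suppose that it has an irreducible component $Z$ of codimension at most $2$. Give $Z$ its reduced structure. For a smooth point $z\in Z$, let $W_z\subset\bar\fg$ be the annihilator of the tangent space $T_zZ\subset\bar\fg^*$. Then $\dim W_z\le2$.

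Let $\bar x\in\bO\otimes\F_p$ be null, and choose $\rX$ by Lemma~\ref{lem-lift}. By Proposition~\ref{prop-projection}, the closure $Z'$ of the image of $Z$ in $\bar\fx^*$ is a proper subvariety. The smooth points of $Z$ that map to smooth points of $Z'$ form a dense open subset $Z_{\bar x}\subset Z$. For $z\in Z_{\bar x}$, the image of $T_zZ$ lies in a tangent space of $Z'$, which is a proper subspace of $\bar\fx^*$. Therefore $W_z\cap\bar\fx\neq0$, and so a nonzero element of $W_z$ kills $\bar x$.

There are only finitely many $\bar x$, so some point $z$ lies in all the sets $Z_{\bar x}$. The space $W_z$ then contradicts Lemma~\ref{lem-pencil}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}
Recall that $\tH_q[1/p]=\cH_q(\Gamma)$. The characteristic variety of $\cH_0(\Gamma)=\Q_p$ is the origin. Those of $\cH_1(\Gamma)$ and $\cH_2(\Gamma)$ have codimension at least $5$ and $3$, by Propositions~\ref{prop-projection} and~\ref{prop-h2}. The module $\cH_3(\Gamma)$ is torsion by Lemma~\ref{lem-rank}(a). With Lemma~\ref{lem-ch}(b), this proves (3) for $\tH_q[1/p]$.

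By \eqref{eq:les} and Proposition~\ref{prop-boundary}, the map $\tH_q[1/p]\to\tH_q^{BM}[1/p]$ has small cokernel for every $q$, and it is an isomorphism for $q\ge3$. Also $\tH_0^{BM}=0$, because the spaces in the tower are connected and noncompact. Parts (a) and (b) of Lemma~\ref{lem-ch} now give the rest of (3), and Lemma~\ref{lem-rank}(a) gives (2).

By (3), we have $\Ext^i_\Lambda(\tH_j[1/p],\Lambda)=0$ whenever $i+j\le3$. The spectral sequence \eqref{eq:ss} therefore gives $\tH_q^{BM}[1/p]=0$ for $q\ge5$. The isomorphism above gives the same for $\tH_q[1/p]$, and \eqref{eq:dual} gives the vanishing of cohomology. This proves (1). \qed

\subsection{Consequences at finite level}

\begin{cor}\label{cor-finite}
There is an integer $c=c(p,K^p)$ with the following property. For all $q\ge5$, $s\ge1$ and $n\ge2$, there is $n'\ge n$ such that $p^c$ kills the image of
\[
H^q(\Gamma_n,\Z/p^s)\longrightarrow H^q(\Gamma_{n'},\Z/p^s).
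\]
No such integer exists for $q=4$.
\end{cor}

\begin{proof}
Since $\Z_p[[K]]$ is noetherian, a single power $p^a$ kills the $p$-power torsion of all the modules $\tH_j$. By Theorem~\ref{thm-main}(1), it kills $\tH_q$ for $q\ge5$. The group $\varinjlim_nH^q(\Gamma_n,\Z/p^s)$ is Pontryagin dual to the middle term of
\[
0\to\tH_q/p^s\to H_q(\widetilde C_\bullet/p^s)\to\tH_{q-1}[p^s]\to0.
\]
For $q\ge5$ it is therefore killed by $p^{2a}$. Each $H^q(\Gamma_n,\Z/p^s)$ is finite, so $c=2a$ works.

If such a $c$ existed for $q=4$, then $s=c+1$ would give $p^c\tH_4=p^{c+1}\tH_4$. Nakayama's lemma would give $p^c\tH_4=0$, contrary to Theorem~\ref{thm-main}(2).
\end{proof}

For example, take $K^p=\prod_{\ell\neq p}\rG(\Z_\ell)$, so that $\Gamma_n$ is the principal congruence subgroup of level $p^n$ in $G_2(\Z)$. Let $L$ be a $G_2(\Z)$-stable lattice in a highest weight representation $\m_\lambda$, and let $\omega\in H^q(G_2(\Z),L)$ with $q=5$ or $6$. Given $s$, the group $\Gamma_n$ acts trivially on $L/p^sL$ for large $n$. The corollary then gives
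\[
p^c\,\omega|_{\Gamma_n}\in p^sH^q(\Gamma_n,L)\qquad\text{for all sufficiently large }n,
\]
with $c$ independent of $\lambda$, $L$, $\omega$ and $s$. In particular, integral classes which restrict to the Eisenstein classes of degrees $5$ and $6$ in \cite{BG20} become divisible, modulo torsion, by arbitrarily high powers of $p$ along the tower.

\end{document}
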